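# Rank two moduli spaces in odd characteristic: Frobenius splitting on every curve from the quantum Hitchin system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an arbitrary smooth projective curve of genus $g\ge2$ over an algebraically closed field of characteristic $p>2$. We prove two properties of the parabolic $SL_2$ quantum Hitchin system on $X$: i) Traces of polynomials in the Hamiltonians are determined by a $p$-curvature equation for projective connections. ii) After marked points are added, this equation has a simple solution. They have the following consequences: i) The moduli spaces of semistable rank two bundles with fixed determinant, with or without parabolic structure, are Frobenius split. Mehta and Ramadas had proved this for a general curve and $p\ge5$. ii) In odd degree the moduli space of bundles is globally $F$-regular. iii) The moduli space with varying determinant is split exactly when $X$ is ordinary.

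## 1 Introduction

A variety in characteristic $p$ is *Frobenius split* if the inclusion $\mathcal O^p\subset\mathcal O$ has an $\mathcal O^p$-linear retraction. The notion is due to Mehta and Ramanathan [1]. On a projective variety it forces the higher cohomology of every ample line bundle to vanish.

Mehta and Ramadas [2] proved that the moduli spaces of rank two parabolic bundles on a general curve are split when $p\geq5$, by degenerating the curve. Sun and Zhou [3] extended this to rank $r$ and $p>3r$, again for a general pointed curve. They also proved that in characteristic zero the moduli spaces with fixed determinant are of globally $F$-regular type [4]. For recent results on moduli of sheaves on surfaces, see [5].

### 1.1 Motivations

These results leave open whether the moduli space of a *given* curve in a *given* characteristic is split, for two reasons: i) Degeneration reaches only an unspecified open set of curves. ii) Reduction from characteristic zero omits an unspecified finite set of primes. Splitting can be lost under specialization, as it is for Jacobians, so neither restriction can be removed formally.

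We settle the question in rank two and odd characteristic: **the moduli spaces with fixed determinant are split for every curve of genus $g\ge2$, every odd $p$ and every choice of parabolic data** (Theorem 3).

The proof uses no degeneration of the curve. A differential operator $f$ on a line bundle is $\mathcal O^p$-linear, so it has a trace in $\mathcal O^p$. If this trace is $1$, then $u\mapsto\operatorname{tr}(u\circ f)$ is a splitting. We find such an $f$ among the polynomials in the quantum Hitchin Hamiltonians, as the projector on a simple point of their spectrum. Such a point becomes accessible once we allow additional marked points, which can be forgotten at the end.

Several ingredients have a history. The Hamiltonians are those of Beilinson and Drinfeld [6]. Their relation with the $p$-curvature of opers was developed, without marked points, by Bezrukavnikov and Travkin [7]; see [8] for the local theory. Describing a spectrum by a functional equation whose coefficients are central $p$-fold products is also a technique for lattice models at roots of unity [9, 10]. Simple solutions of the $p$-curvature equation are analogues of Mochizuki's nilpotent ordinary indigenous bundles [11], and their description by differentials is close to that of Bouw and Wewers [12]. We prove the versions of these results that we need. The new steps are the construction of a simple solution on an arbitrary curve and the passage from it to a splitting.

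### 1.2 Organization of the paper

Section 2 defines the Hamiltonians and states the results quoted from the literature. Section 3 derives the functional equation and the trace formula. Section 4 constructs a simple solution, and Section 5 deduces the splitting. Appendix A proves the existence statement on curves used in Section 4.

## 2 The quantum Hitchin system

### 2.1 Definitions and first properties

Throughout, $k$ is algebraically closed of characteristic $p>2$, and $X$ is a smooth connected projective curve over $k$ of genus $g\geq 2$ with canonical bundle $K$. Let $M(\Lambda)$ be the moduli space of semistable rank two bundles with determinant $\Lambda$. It is a normal projective variety of dimension $3g-3$, smooth when $\deg\Lambda$ is odd. **Until Section 5, $\deg\Lambda$ is odd.**

For a finite set $D\subset X$, let $Y=Y_D$ parametrize bundles $E\in M(\Lambda)$ together with lines $\ell_x\subset E_x$, $x\in D$. It is a $(\mathbb P^1)^{|D|}$-bundle over $M(\Lambda)$, of dimension
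$$n=3g-3+|D|.$$
A cotangent vector to $Y$ is a traceless Higgs field $\varphi\in H^0(\operatorname{End}E\otimes K(D))$ whose residue at each $x\in D$ kills $\ell_x$. Fix a basis $q_1,\dots,q_n$ of $H^0(K^2(D))$. The classical Hamiltonians are the functions $I_a$ on $T^*Y$ defined by
$$-\det\varphi=\sum_a I_a(\varphi)\,q_a .$$

**Lemma 1.** *If $D\neq\emptyset$, the $I_a$ are algebraically independent, and $k(I_1,\dots,I_n)$ is separably closed in $k(T^*Y)$.*

*Proof.* It suffices to show that the general fibre of $(I_1,\dots,I_n)$ is nonempty and irreducible. Put $N=K(D)$. Since $K^2(D)$ is very ample, a general $q\in H^0(K^2(D))$ has only simple zeros as a section of $N^2$, and these include $D$. It defines a smooth ramified double cover $\pi:X_q\to X$.

By the spectral correspondence [13], pairs $(E,\varphi)$ with $\det E\simeq\Lambda$, $\operatorname{tr}\varphi=0$ and $-\det\varphi=q$ correspond to line bundles $\mathcal L$ on $X_q$ with prescribed norm, through $E=\pi_*\mathcal L$. The residues of $\varphi$ are nonzero and nilpotent, so they determine the $\ell_x$. Since $\pi$ is ramified, these $\mathcal L$ form an irreducible variety [14], of dimension $g-1+\deg N=n$.

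If $\xi\subset E$ is a destabilizing line bundle, then $\mathcal L=\pi^*\xi(B)$ with $B$ effective and $\deg B\le\deg N$. Given $B$, the norm condition leaves finitely many choices of $\xi$. So the unstable pairs have dimension at most $\deg N<n$, and the stable ones form a nonempty open set. $\square$

### 2.2 Differential operators

For a line bundle $L$ on $Y$, let $\mathcal D$ be the sheaf of crystalline differential operators on $L$. In étale coordinates $y_j$ and a trivialization of $L$, it is the free $\mathcal O$-module on the monomials in $\partial_1,\dots,\partial_n$. We use the following facts from [15, §2].

- The centre of $\mathcal D$ is $\mathcal O^p[\partial_1^p,\dots,\partial_n^p]$, canonically identified with $\mathcal O_{T^*Y}^{\,p}$.
- Over its centre, $\mathcal D$ is an Azumaya algebra of degree $p^n$.
- Its restriction to the zero section $\partial_j^p=0$ is $\mathcal End_{\mathcal O^p}(L)$.

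In particular each $I_a^p$ is a central section of $\mathcal D$, and it acts by zero on $L$.

Choose even integers $\lambda_x\ge0$ for $x\in D$, and take
$$L=\big(\det R\Gamma(X,E)\big)^{2}\otimes\bigotimes_{x\in D}\ell_x^{-\lambda_x}.$$
This is defined on the stack of bundles with an isomorphism $\det E\simeq\Lambda$. It descends to $Y$ because the automorphism $-1$ acts trivially.

### 2.3 The commuting Hamiltonians

Consider projective connections $\partial_z^2-T:K^{-1/2}\to K^{3/2}$ that are regular outside $D$ and satisfy
$$T=\frac{\lambda_x(\lambda_x+2)}{4z^2}+O(z^{-1})\qquad\text{at }x\in D. \tag{2.1}$$
Locally they form a torsor under $K^2(D)$, and $H^1(K^2(D))=0$. So the global ones form an affine space
$$T_c=T_0+\sum_a c_aq_a,\qquad c\in\mathbb A^n.$$
Fix $x_0\notin D$ and a formal coordinate there. We write $T_c(z)$ and $q_a(z)$ for the Taylor expansions at $x_0$. All the data $X,\Lambda,D,x_0,q_a,T_0$ lift to the Witt ring $W(k)$, and hence so do $Y$ and $L$. The constructions below are made over $W(k)$ and commute with base change.

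Let $\mathfrak g=\mathfrak{sl}_2$ with standard basis $e,h,f$. Put $\mathfrak g_-=t^{-1}\mathfrak g[t^{-1}]$ and $G_+=SL_2[[t]]$. For $J\in\mathfrak g$ set $J_m=Jt^m$ and
$$J(z)=\sum_{m\ge0}J_{-m-1}z^m,\qquad S(z)=\tfrac14h(z)^2+\tfrac12\big(e(z)f(z)+f(z)e(z)\big)\in U(\mathfrak g_-)[[z]].$$
Let $\rho:\widehat Y\to Y$ be the space of trivializations of $E$ on the formal disc at $x_0$, compatible with a fixed trivialization of $\Lambda$. The first result we quote is the following.

**(A)** ([16], and [17] over an arbitrary base.) *The regluing action of $SL_2((t))$ on bundles trivialized at $x_0$ lifts to an action of its determinant central extension on $(\det R\Gamma)^{-1}$, of level one. This extension is split over $G_+$ and is equivariant for loop rotation. Its Lie algebra is the affine algebra $\widehat{\mathfrak g}$.*

Stability is an open condition, so $\widehat{\mathfrak g}$ acts on $\rho^*L$, with level $-2$. Over $k$ this action respects $p$-th powers, because it comes from a group. Moreover
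$$e_m^{[p]}=f_m^{[p]}=0,\qquad h_m^{[p]}=h_{pm}.$$
Indeed, a central term is excluded by loop rotation for $m\ne0$ and by the splitting for $m=0$.

Identify $U(\mathfrak g_-)$ with the vacuum module $\mathbb V$ of level $-2$, and put $\mathfrak z=\mathbb V^{G_+}$. Invariant vectors define equivariant endomorphisms of $\mathbb V$, so $\mathfrak z$ is a subalgebra of $U(\mathfrak g_-)$.

The sheaf $\rho^*\mathcal D$ is a left $\widehat{\mathfrak g}$-module and a right $\mathcal D$-module. Locally it is the polynomial ring $\mathcal O_{\widehat Y}[\partial_1,\dots,\partial_n]$, on which $\xi\in\widehat{\mathfrak g}$ acts as
$$\tilde\xi+\sigma(\xi),\qquad \sigma(\xi)=\sum_j\xi(y_j)\,\partial_j. \tag{2.2}$$
Here $\tilde\xi$ acts on the coefficients, viewed as sections of $\rho^*L$, and $\sigma(\xi)$ acts by multiplication. By Serre duality $\sigma(J(z))=\pm\operatorname{tr}(J\varphi(z))$, with a sign independent of $J$. Therefore
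$$\tfrac14\sigma(h(z))^2+\sigma(e(z))\sigma(f(z))=\sum_aI_aq_a(z). \tag{2.3}$$
The map $u\mapsto u\cdot1$ from $\mathbb V$ to sections of $\rho^*\mathcal D$ is $G_+$-equivariant. On invariants it gives an algebra homomorphism
$$\theta:\mathfrak z\to\Gamma(Y,\mathcal D).$$

The second quoted result is the quantization of the Hitchin system.

**(B)** ([6, 18]; for marked points see [19, §9] and [20].) *In characteristic zero, the coefficients of $S(z)$ commute and belong to $\mathfrak z$. The series $\theta(S(z))$ is the expansion of an operator-valued projective connection, regular outside $D$ and satisfying (2.1). That is, $\theta(S(z))-T_0(z)\in\sum_a\Gamma(Y,\mathcal D)\,q_a(z)$.*

**Proposition 1.** *Over $k$, the coefficients of $S(z)$ commute and belong to $\mathfrak z$. There are commuting second order operators $H_a\in\Gamma(Y,\mathcal D)$, with symbols $I_a$, such that*
$$\theta(S(z))=T_H(z):=T_0(z)+\sum_aH_aq_a(z). \tag{2.4}$$

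*Proof.* Work over $W(k)$. The series $q_a(z)$ are linearly independent modulo $p$, so some $n$ of their Taylor coefficients form an invertible matrix. Define the $H_a$ by imposing (2.4) on those coefficients. All the modules involved are torsion free, so invariance, commutativity and the rest of (2.4) follow from (B). The symbols are given by (2.3). Now reduce modulo $p$. $\square$

## 3 Characterization of the spectrum

From now on we work over $k$, with $D\neq\emptyset$.

### 3.1 The $p$-curvature of a projective connection

Let $A$ be a commutative $k$-algebra and $T\in A[[z]]$. Put
$$\nabla=\partial_z-\begin{pmatrix}0&1\\T&0\end{pmatrix},\qquad \mathcal P(T)=-\det(\nabla^p).$$
The operator $\nabla^p$ is $A[[z]]$-linear, and the coefficients of $\mathcal P(T)$ are universal polynomials in those of $T$. We shall use Jacobson's formula
$$(\partial+a)^p=\partial^p+a^p+\partial^{p-1}(a),$$
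valid for a derivation $\partial$ and an element $a$ of a commutative ring of characteristic $p$.

**Lemma 2.** *a) If $T=\chi^2+\chi'$, then $\mathcal P(T)=(\chi^p+\chi^{(p-1)})^2$.*

*b) Let $w\in k[[z]]^\times$ satisfy $w^{(p-1)}=-1$, and let $T=\chi^2+\chi'$ with $\chi=-w'/2w$. Then for $\delta\in k[[z]]$ and $\varepsilon^2=0$,*
$$\mathcal P(T+\varepsilon\delta)=-\varepsilon\,(\delta/w)^{(p-1)}.$$

*Proof.* a) We have $\nabla(1,\chi)^t=-\chi\,(1,\chi)^t$. So $\nabla$ is triangular in the basis $(1,\chi)^t,(0,1)^t$, with diagonal entries $\partial_z\mp\chi$. Apply Jacobson's formula.

b) Put $u=w^{-1/2}$. In the basis $(u,u')^t,\ (0,1/u)^t$, the connection attached to $T+\varepsilon\delta$ is
$$\partial_z-\begin{pmatrix}0&w\\ \varepsilon\delta/w&0\end{pmatrix}.$$
Modulo $\varepsilon$, its $p$-th power has upper right entry $-w^{(p-1)}=1$, and the other entries vanish. The lower left entry is $-\varepsilon(\delta/w)^{(p-1)}$. Taking the determinant gives the claim. $\square$

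### 3.2 The $p$-th powers as central elements

**Proposition 2.** *In $\Gamma(Y,\mathcal D)[[z]]$ we have*
$$\mathcal P(T_H(z))=\sum_aI_a^p\,q_a(z)^p. \tag{3.1}$$

*Proof.* For $\xi\in\widehat{\mathfrak g}$, the element $\bar\xi=\xi^p-\xi^{[p]}$ is central in the enveloping algebra and depends $p$-linearly on $\xi$. Put
$$\bar J(z)=\sum_{m\ge0}\overline{J_{-m-1}}\,z^{pm},\qquad \bar S(z)=\tfrac14\bar h(z)^2+\bar f(z)\bar e(z).$$
We first prove that
$$\mathcal P(S(z))=\bar S(z)\quad\text{in }U(\mathfrak g_-)[[z]]. \tag{3.2}$$

*Both sides have coefficients in $\mathfrak z$.* For the left side this follows from Proposition 1. For the right side, $\bar\xi$ kills the vacuum vector when $\xi\in\mathfrak g[[t]]$. It also does so when $\xi$ is central, since the level lies in $\mathbb F_p$. Hence $\xi\mapsto\bar\xi$ induces a $G_+$-equivariant, $p$-linear, multiplicative map
$$\operatorname{Sym}\big(\mathfrak g((t))/\mathfrak g[[t]]\big)\to\mathbb V.$$
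The coefficients of $\frac14h(z)^2+f(z)e(z)$ are invariant in the symmetric algebra, and their images are the coefficients of $\bar S(z)$.

*The Harish-Chandra projection is injective on $\mathfrak z$.* On the weight zero subalgebra of $U(\mathfrak g_-)$, order monomials with the $f_m$ on the left and the $e_m$ on the right. Let $\gamma$ retain the monomials involving only the $h_m$. It is an algebra homomorphism.

The symbol of a nonzero $u\in\mathfrak z$ is a nonzero $G_+$-invariant polynomial function on $\mathfrak g[[t]]$. Elements with regular semisimple constant term are dense, and they are $G_+$-conjugate to elements of $k[[t]]h$. So the symbol has nonzero restriction to $k[[t]]h$. This restriction is the top degree part of $\gamma(u)$, and thus $\gamma(u)\ne0$.

*The projections agree.* The commutation relations give $[e(z),f(z)]=h'(z)$. Hence $\gamma(S(z))=\chi^2+\chi'$ with $\chi=h(z)/2$. Comparing coefficients, we also have $\bar h(z)=h(z)^p+h^{(p-1)}(z)$. Lemma 2a now gives
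$$\gamma\big(\mathcal P(S(z))\big)=\tfrac14\bar h(z)^2=\gamma(\bar S(z)).$$
This proves (3.2).

It remains to apply $\theta$. By (2.2) and Jacobson's formula, $\xi^p$ acts on $\rho^*\mathcal D$ as
$$\tilde\xi^{\,p}+\sum_j\xi^p(y_j)\partial_j+\sigma(\xi)^p.$$
The first two terms are the action of $\xi^{[p]}$. So $\bar\xi$ acts as multiplication by $\sigma(\xi)^p$, and $\theta(\bar S(z))$ is the $p$-th power of (2.3). $\square$

### 3.3 Functional equation and trace formula

We write $\operatorname{tr}_L$ for the trace of an endomorphism of $L$, viewed as a locally free $\mathcal O_Y^p$-module of rank $p^n$.

**Theorem 1.** *There are polynomials $P_a=c_a^p+(\text{terms of lower total degree})$ such that*
$$\mathcal P(T_c(z))=\sum_aP_a(c)\,q_a(z)^p,\qquad P_a(H)=I_a^p. \tag{3.3}$$
*Let $\mathcal B=k[c]/(P_1,\dots,P_n)$ be the coordinate ring of the equation $\mathcal P(T_c)=0$. Then for every $F\in k[c]$,*
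$$\operatorname{tr}_LF(H)=\operatorname{Tr}_{\mathcal B/k}(F). \tag{3.4}$$

*Proof.* The series $q_a(z)^p$ are linearly independent. Define the $P_a$ by imposing the first identity in (3.3) on $n$ suitable Taylor coefficients. Then (3.1) gives $P_a(H)=I_a^p$, and shows that the whole first identity holds at $c=H$.

By Lemma 1 the symbols of the $H_a$ are algebraically independent, and hence so are the $H_a$. So the first identity holds in $k[c][[z]]$. Comparing symbols in $P_a(H)=I_a^p$ shows that the top degree part of $P_a$ is $c_a^p$.

It follows that $\mathcal A=k[H]$ is free over $\mathcal Z=k[I_1^p,\dots,I_n^p]$, with basis the $p^n$ monomials having all exponents less than $p$. Let $\mathbb K=k(T^*Y)^p$, and let $\mathbb D$ be the generic fibre of $\mathcal D$. It is a central simple $\mathbb K$-algebra of degree $p^n$.

By Lemma 1, the fraction field of $\mathcal Z$ is separably closed in $\mathbb K$. So $\mathbb E=\mathcal A\otimes_{\mathcal Z}\mathbb K$ is a local $\mathbb K$-algebra of dimension $p^n$, and it maps to $\mathbb D$. Let $\kappa$ be its residue field. For $b\in\mathbb E$, the characteristic polynomial of $b$ on any finite $\mathbb E$-module is a power of its characteristic polynomial on $\kappa$. Apply this to the modules $\mathbb E$ and $\mathbb D$, and compare degrees. We find that the reduced characteristic polynomial of $b$ in $\mathbb D$ equals its characteristic polynomial on $\mathbb E$. In particular,
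$$\operatorname{Trd}F(H)=\operatorname{Tr}_{\mathcal A/\mathcal Z}F(H).$$

Both sides are sections of the centre of $\mathcal D$, so we may restrict this identity to the zero section. The left side becomes $\operatorname{tr}_LF(H)$. On the right all the $I_a^p$ become zero, which gives $\operatorname{Tr}_{\mathcal B/k}(F)$. $\square$

## 4 Construction of a simple solution

### 4.1 Twisted differentials

For $j\in\mathbb Z$, the bundle $K^{pj}$ has a canonical connection $d:K^{pj}\to K^{pj+1}$. There is also the Cartier operator $C:K^{pj+1}\to K^{j+1}$, given in a local coordinate by
$$C\Big(\sum_i a_iz^i\,dz^{pj+1}\Big)=\sum_i a_{pi+p-1}^{1/p}\,z^i\,dz^{j+1}.$$
For rational sections and for Laurent series, we have $C(u^p\eta)=u\,C(\eta)$ and $\ker C=\operatorname{im}d$, and $\ker d$ consists of the $p$-th powers. Since $p\ge3$, a section $\eta$ with a pole of order at most $3$ has $C(\eta)$ regular exactly when its coefficient of $z^{-1}$ vanishes. We call that coefficient its residue.

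**Proposition 3.** *Let $\Sigma\subset X$ be finite. There are a finite set $R$, disjoint from $\Sigma$, and a rational section $\omega$ of $K^{1-p}$ such that:*

*a) $C(\omega)=1$;*

*b) $\operatorname{div}\omega=Z-2R$, where $Z$ is reduced, nonempty and disjoint from $R$;*

*c) the only $v\in H^0(\mathcal O(R))$ with $C(v\omega)=0$ is $v=0$.*

*Proof.* See Appendix A. $\square$

Write $\omega=w(z)\,dz^{1-p}$ in a local coordinate. Condition a) says that $w=s'+z^{p-1}$ for a Laurent series $s$, and in particular $w^{(p-1)}=-1$. At a point of $R$ we can take $s$ with a simple pole, and then
$$\operatorname{res}(w)=0,\qquad\operatorname{res}(sw)=0, \tag{4.1}$$
because $ss'=(s^2/2)'$.

### 4.2 Simplicity

**Theorem 2.** *For every finite $\Sigma\subset X$ there are a nonempty $D\supset\Sigma$, even weights $\lambda_x$ and a point $x_0\notin D$ for which $\operatorname{Spec}\mathcal B$ has a reduced point.*

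*Proof.* Take $\omega$ as in Proposition 3. Put $D=Z\cup\Sigma$, with $\lambda_x=p+1$ on $Z$ and $\lambda_x=0$ on $\Sigma\setminus Z$. Choose $x_0\notin D\cup R$.

*The solution.* Set $\chi=-w'/2w$ and $T=\chi^2+\chi'$. A $p$-th power has zero logarithmic derivative, so $\chi$ transforms as it would for a one-form $w\,dz$. Hence $T$ is a rational projective connection. Where $\omega$ has order $j$, we have $\chi=-j/2z+\chi_0+O(z)$ and
$$T=\frac{j(j+2)}{4z^2}-\frac{j\chi_0}{z}+O(1).$$
On $R$ we have $j=-2$, and $\chi_0=0$ by (4.1). So $T$ is regular there. On $D$ we have $j\equiv\lambda_x \pmod p$, so (2.1) holds. Thus $T=T_{c^0}$ for some $c^0$.

By Lemma 2b and (3.3), all the $P_a$ vanish at $c^0$, and the kernel of their Jacobian matrix is
$$\{\delta\in H^0(K^2(D)):\ C(\delta/\omega)=0\}.$$
We must show that any such $\delta$ is zero.

*Normalized primitives.* If $C(\eta)=0$, there is a unique $u$ with $du=\eta$ and $C(u\omega)=0$. Indeed, from any primitive $u_0$ one obtains it as
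$$u=u_0-C(u_0\omega)^p. \tag{4.2}$$
This holds both for rational sections and for Laurent series. By uniqueness, the poles of the rational section $u$ can be computed from local primitives.

Let $U$, a rational section of $K^p$, be the normalized primitive of $\delta/\omega$. Let $v$, a rational function, be the normalized primitive of $U\omega$. We claim that $v\in H^0(\mathcal O(R))$.

*Outside $R$.* The section $\delta/\omega$ has at most double poles on $Z$. It has no pole on $\Sigma\setminus Z$, since its residues vanish. So it has a local primitive $U_0$ with $U_0\omega$ regular. By (4.2), $U\omega$ is regular. Applying (4.2) again shows that $v$ is regular.

*At a point of $R$.* Here $\delta/\omega=O(z^2)$, so we can take $U_0=O(z^3)$. Then $U_0\omega$ is regular, and (4.2) gives $U=a+O(z^3)$ with $a\in k$. Therefore $U\omega$ has a local primitive
$$v_0=as+O(z^2).$$
By (4.1), $v_0\omega$ has no residue, and its pole has order at most $3$. So $C(v_0\omega)$ is regular, and by (4.2) $v$ has at most a simple pole.

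This proves the claim. Since $C(v\omega)=0$, Proposition 3c gives $v=0$. Hence $U=0$ and $\delta=0$. $\square$

**Remark 1.** The conditions $\chi_0=0$ on $R$ are Bethe equations of Gaudin type, with roots $R$ and sites $Z$. For prescribed sites they are nonlinear. We prescribe the roots instead. The equations are then linear in $\omega$, and the sites are read off as its zeros.

## 5 Frobenius splitting of the moduli spaces

We use two standard facts [21, §1.1]. First, a splitting descends along any morphism $\pi$ with $\pi_*\mathcal O=\mathcal O$. Second, a normal variety is split if it has a split open subset whose complement has codimension at least two.

**Theorem 3.** *Let $X$ be any smooth connected projective curve of genus $g\ge2$ over an algebraically closed field of characteristic $p>2$, and let $\Lambda$ be any line bundle on $X$. Then $M(\Lambda)$ is Frobenius split. So is the moduli space of semistable rank two parabolic bundles with determinant $\Lambda$, for any marked points and any weights.*

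*Proof.* *Odd degree.* Fix a finite set $\Sigma$, and take $D$ and $L$ from Theorem 2. Let $F\in k[c]$ represent the idempotent of $\mathcal B$ supported at the reduced point. Then $\operatorname{Tr}_{\mathcal B/k}(F)=1$. By (3.4), the $\mathcal O^p$-linear map
$$\mathcal O_{Y_D}\to\mathcal O^p_{Y_D},\qquad u\mapsto\operatorname{tr}_L\big(u\circ F(H)\big)$$
sends $1$ to $1$. So $Y_D$ is split. Forgetting the lines outside $\Sigma$ shows that $Y_\Sigma$ is split. In particular, so is $Y_\emptyset=M(\Lambda)$.

*Even degree.* Fix $x\in X$ and form $Y_{\{x\}}$ for the odd determinant $\Lambda(x)$. For stable $E$, the kernel of $E\to E_x/\ell_x$ is semistable with determinant $\Lambda$. This defines a projective morphism $\pi:Y_{\{x\}}\to M(\Lambda)$, which is a $\mathbb P^1$-bundle over the dense stable locus. As $M(\Lambda)$ is normal, $\pi_*\mathcal O=\mathcal O$, and the splitting descends.

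*Parabolic bundles.* Let $\Sigma\ne\emptyset$ be the set of points with a nontrivial flag. An elementary modification at one of them, with the corresponding change of weight, lets us assume that the degree is odd. The moduli space is normal of dimension $3g-3+|\Sigma|$. Its strictly semistable locus has dimension at most $g$, hence codimension at least two. In the stack of bundles with flags, those with unstable underlying bundle have codimension $g\ge2$. So outside a closed set of codimension at least two, the moduli space is an open subset of the split variety $Y_\Sigma$. $\square$

**Corollary 1.** *Under the hypotheses of Theorem 3:*

*a) On each of these moduli spaces, every ample line bundle has vanishing higher cohomology.*

*b) If $\deg\Lambda$ is odd, $M(\Lambda)$ is globally $F$-regular.*

*c) The moduli space $\mathcal U$ of semistable rank two bundles of degree $d$, with varying determinant, is split if and only if $X$ is ordinary.*

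*Proof.* a) This holds on every split projective variety [1].

b) $M(\Lambda)$ is a smooth Fano variety. A splitting is given by a section of the $(p-1)$-th anticanonical power, and it is a splitting along the zero divisor of that section. This divisor is ample, so its complement is smooth and affine. These two properties imply global $F$-regularity [22, Theorem 3.9].

c) Let $\deg\Lambda=d$. Since $p$ is odd, the tensor product map $M(\Lambda)\times\operatorname{Jac}X\to\mathcal U$ is étale of degree $2^{2g}$. It is the pull-back along $\det$ of multiplication by $2$ on the Jacobian. An abelian variety is split exactly when it is ordinary [23].

If $X$ is ordinary, the product is therefore split, and the splitting descends to $\mathcal U$ by means of the trace divided by $2^{2g}$. Conversely, the same description gives $\det_*\mathcal O_{\mathcal U}=\mathcal O$. So a splitting of $\mathcal U$ induces one of the Jacobian. $\square$

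## 6 Outlook

The argument does not cover $p=2$ or higher rank. The trace formula rests on the Azumaya property, the irreducibility of the general Hitchin fibre and the identity (3.2), and we expect it to extend to other groups. The main missing step there is an analogue of Theorem 2. A reduced point is more than is needed: by (3.4), any solution of multiplicity prime to $p$ produces a splitting.

## Appendix A. Proof of Proposition 3

Call a finite set $R\subset X$ *large* if it is disjoint from $\Sigma$ and
$$|R|\ge(p+1)(2g-2)+4.$$
Then $H^1(K^{-p}(R-3x))=0$ for every $x\in X$. Put
$$\mathcal W_R=\{\omega\in H^0(K^{1-p}(2R)):\ C(\omega)=1\}.$$

### A.1 Zeros and poles

**Lemma 3.** *For large $R$, the set $\mathcal W_R$ is a nonempty affine space, and its general element satisfies condition b).*

*Proof.* The equation $C(\omega)=1$ has the local solutions $z^{p-1}dz^{1-p}$. Their differences are locally exact, so they form a cocycle in the sheaf $d(K^{-p}(R))$. This sheaf is a quotient of $K^{-p}(R)$ on a curve, so its $H^1$ vanishes. Hence the local solutions can be corrected to a global one.

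The space $\mathcal W_R$ is stable under adding $dG$ for $G\in H^0(K^{-p}(R))$. At any point, the first three Laurent coefficients of $G$ can be prescribed. So at each point of $R$, the general $\omega$ has a pole of order exactly two.

At $x\notin R$, a multiple zero imposes two independent conditions, because $p\ne2$. As $x$ varies in a curve, the general $\omega$ has only simple zeros. Their number is $2|R|-(p-1)(2g-2)>0$. $\square$

### A.2 Injectivity

For $\omega\in\mathcal W_R$, consider the $k$-linear map $v\mapsto C(v\omega)^p$ on $H^0(\mathcal O(R))$. It depends affinely on $\omega$. Let $\nu$ be the least dimension of its kernel, over **all** large $R$ and all $\omega\in\mathcal W_R$. By semicontinuity and Lemma 3, the minimum is attained at a pair $(R,\omega)$ satisfying a) and b). Let $v$ be in the kernel for this pair. We show that $v=0$.

*Step 1: behaviour on $R$.* Put $U=dv/\omega$, a rational section of $K^p$. At a point of $R$, write
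$$v=as+b+cz+O(z^2).$$
The residue of $v\omega$ vanishes, so (4.1) gives $c=0$. Hence $v'=aw+O(z)$ and
$$U=a+O(z^3). \tag{A.1}$$
The only possible poles of $U$ are therefore simple poles on $Z$.

*Step 2: adding poles.* Let $R_1$ be a finite set disjoint from $R\cup Z\cup\Sigma$, and let $G\in H^0(K^{-p}(R_1))$. Then
$$\omega_\varepsilon=\omega+\varepsilon\,dG\in\mathcal W_{R\cup R_1}\qquad\text{for all }\varepsilon\in k.$$
Consider the corresponding maps on $H^0(\mathcal O(R+R_1))$. At $\varepsilon=0$ the kernel still has dimension $\nu$, because a pole on $R_1$ would produce a nonzero residue. By minimality, the kernel has dimension at least $\nu$ for every $\varepsilon$.

So the rank is constant near $\varepsilon=0$, and the kernels form a vector bundle there. In particular $v$ extends to first order: there is $v_1\in H^0(\mathcal O(R+R_1))$ such that
$$\eta=v_1\omega+v\,dG\qquad\text{satisfies}\qquad C(\eta)=0.$$

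*Step 3: the residue theorem.* Consider the rational one-form
$$\Omega=U\eta+vG\,dU.$$
Its poles lie in $R\cup R_1\cup Z$, and its residues are as follows.

- On $R$, the section $\eta$ has a pole of order at most $3$ and no residue. By (A.1), $U\eta$ has no residue and $vG\,dU$ is regular.
- At $y\in R_1$, write $G=g_{-1}z^{-1}+O(1)$. Since $\eta$ has no residue, $\eta=-v(y)g_{-1}z^{-2}+O(1)$. The two terms of $\Omega$ have residues $\mp v(y)g_{-1}U'(y)$, which cancel.
- At $x\in Z$, the form $Uv_1\omega$ is regular, and the rest of $\Omega$ is $v\,d(GU)$. Its residue is $-\operatorname{res}_x(GU\,dv)=-G(x)\,v'(x)^2/w'(x)$.

Consequently
$$\sum_{x\in Z}G(x)\,\frac{v'(x)^2}{w'(x)}=0. \tag{A.2}$$

*Step 4: conclusion.* If $R_1$ has enough points, then $H^1(K^{-p}(R_1-Z))=0$, and the values of $G$ on $Z$ are arbitrary. So (A.2) forces $dv$ to vanish on $Z$, and $U$ is regular everywhere.

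By (A.1), $dU$ is then a global section of $K^{p+1}(-2R)$, which has negative degree. Thus $dU=0$, and $U=u^p$ for some $u\in H^0(K)$. It follows that
$$u=C(U\omega)=C(dv)=0,$$
so $dv=0$. Then $v$ is a $p$-th power with at most simple poles, hence a constant. Finally $v=C(v\omega)^p=0$. This proves c). $\square$
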